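\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{applemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title{Rigidity of Linear Lie Brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a VB-algebroid over a compact manifold whose base algebroid surjects onto the Lie algebroid of a compact groupoid. We prove that it is smoothly rigid if its linear deformation cohomology is zero in degree one and Hausdorff in degree two. For transversely analytic structures the Hausdorff condition can be dropped. Nothing is assumed about isotropy, integrability or the rank of the core-anchor. Applications include rigid bundles of Lie algebras with jumping fibers, and rigid non-integrable Lie algebroids.
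\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A Lie algebra without non-trivial infinitesimal deformations is rigid: all nearby brackets are isomorphic to it. This theorem of Nijenhuis and Richardson \cite{NR} is one of the main reasons for studying deformation cohomology. Crainic and Moerdijk \cite{CM} extended the cohomology to Lie algebroids, and La Pastina and Vitagliano \cite{LV} developed it for VB-algebroids, the infinitesimal models of vector bundles over differentiable stacks. In both cases deformations are the Maurer-Cartan elements of a differential graded Lie algebra (DGLA). But this DGLA is infinite dimensional and, unless the anchor is surjective, it is not elliptic. So it is not clear that the vanishing of its cohomology says anything about actual deformations.

Most of what is known in the intransitive case concerns compact groupoids and their algebroids. Crainic and Moerdijk proposed a rigidity conjecture for these, whose cohomological form was proved by Arias Abad and Sch\"atz \cite{AS}. Compact groupoids are themselves rigid \cite{CMS,dHF}. The Nash-Moser method gives the linearization theorems of Conn \cite{Conn} and of Monnier and Zung \cite{MZ}, Hamilton's theorem on foliations with compact leaves \cite{Ham1}, and M\u{a}rcu\c{t}'s rigidity theorem for Poisson structures \cite{Mar}; see \cite{Wang} for a general framework. These four theorems rest on homotopy operators that lose a fixed number of derivatives.

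Here we keep a compactness condition on the leaves, and remove all conditions on the isotropy. We say that a Lie algebroid $A$ \emph{has a compact quotient} if it surjects, over the identity, onto the algebroid of a compact Lie groupoid. Over a compact manifold, this holds for algebroids of compact groupoids, transitive algebroids, bundles of Lie algebras, and all regular algebroids whose leaves are compact with finite holonomy. Our main result, Theorem \ref{thm:main}, says that \emph{a VB-algebroid $W$ over such an $A$ is rigid whenever $H^1_{\mathrm{def,lin}}(W)=0$ and $H^2_{\mathrm{def,lin}}(W)$ is Hausdorff}. If $W$ is analytic transversely to the leaves, the first condition is enough. The nearby structures are arbitrary smooth ones, and their base algebroid is allowed to vary. Taking $W=A$ we get the same statement for Lie algebroids.

The difficulty is that the cohomology may jump from leaf to leaf, and the restriction to a single leaf may have obstructed deformations. Finding a primitive then involves division by a matrix of functions of non-constant rank, and in general this cannot be done with a fixed loss of derivatives. Instead of homotopy operators, we construct \emph{approximate primitives}, one for each length scale, with bounds that are polynomial in the scale. This suffices for the Nash-Moser iteration. The construction needs analytic coefficients, but we show that our cohomological assumptions force analyticity. We do not know whether the Hausdorff condition is needed in the smooth case.

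There are two sections. Section \ref{sec:theory} contains the general theory. We state the main theorem in Subsection \ref{sub:statement}, and in Subsection \ref{sub:reduction} we reduce the deformation complex near a leaf to a family of finite dimensional complexes. Subsection \ref{sub:criterion} shows that approximate primitives imply rigidity. They are constructed in Subsection \ref{sub:analytic} for analytic structures, and in Subsection \ref{sub:smooth} for smooth ones. Section \ref{sec:examples} is devoted to examples: algebroids of compact groupoids, partial connections, Lie algebra actions, bundles of Lie algebras and central extensions. The last of these shows that a Lie algebroid need not be a limit of integrable ones. The division estimate is proved in Appendix \ref{app}.

We use the degree conventions of \cite{LV}, so our $H^1_{\mathrm{def}}$ is the $H^2_{\mathrm{def}}$ of \cite{CM}. Manifolds and groupoids are Hausdorff and without boundary. We write $\|\cdot\|_k$ for $C^k$ norms of sections supported in a fixed compact set. Constants $C,C_k,\dots$ may change from line to line.

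\section{Rigidity of VB-algebroids}\label{sec:theory}

\subsection{Linear deformations and compact quotients}\label{sub:statement}

Let $(W\Rightarrow E;A\Rightarrow M)$ be a VB-algebroid with core $C$, and put $L=C^\bullet_{\mathrm{def,lin}}(W)$. We recall some facts from \cite[Subsection 1.3]{LV}. The DGLA $L$ consists of the linear vector fields on the graded vector bundle $W[1]_E\to A[1]$, and $\delta=[d_W,-]$. The VB-algebroid structures on the double vector bundle (DVB) underlying $W$ are the fields $d_W+c$, where $c\in L^1$ solves the Maurer-Cartan equation $\delta c+\frac12[c,c]=0$. A smooth path $s_t\in L^0$, supported in a compact subset of $M$, generates a DVB isotopy. It carries $d_W+a(0)$ to $d_W+a(t)$, where
\begin{equation}\label{eq:gauge}
\dot a=[s_t,a]-\delta s_t .
\end{equation}
When $E$ and $C$ have rank zero, $W=A$ and $L=C^\bullet_{\mathrm{def}}(A)$.

\begin{definition}
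For compact $M$, the VB-algebroid $W$ is \emph{rigid} if there are $l$ and $\varepsilon>0$ such that every VB-algebroid structure $d_W+c$ with $\|c\|_l<\varepsilon$ is carried to $d_W$ by a smooth DVB isotopy.
\end{definition}

The complex $L$ is a DG-module over $\Omega^\bullet_A$. A splitting of the DVB and a choice of connections identify it with the sections of
\[
\wedge^\bullet A^*\otimes\big(A[1]\oplus TM\oplus\End(C[1]\oplus E)\big)\longrightarrow M .
\]
Norms and supports refer to this bundle. The bracket has order one in each entry, and for $s\in L^0$ the operator $[s,-]$ is a derivation of the bundle. The difference of two solutions of \eqref{eq:gauge} satisfies $\dot u=[s_t,u]$, and so does the curvature $\delta a+\frac12[a,a]$ of a solution. Hence their zero sets are transported by the isotopy of $M$.

We write $a^s$ for the value at $t=1$ of the solution of \eqref{eq:gauge} with $s_t=s$ and $a(0)=a$.

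\begin{lemma}\label{lem:flow}
All cochains below are supported in a fixed compact set.
\begin{enumerate}
\item If $\|a\|_1,\|s\|_2\le1$, then for $l\ge1$
\[
\|a^s\|_l\le C_l(\|a\|_l+\|s\|_{l+1}),\qquad
\|a^s-a+\delta s\|_0\le C\|s\|_1(\|a\|_1+\|s\|_2).
\]
\item If $2^{jm}\|s_j\|_k\to0$ for all $m,k$, then the successive gauge transformations by $s_0,s_1,\dots$ converge to the end point of a smooth DVB isotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation \eqref{eq:gauge} is a linear transport equation whose coefficients are linear in the $1$-jet of $s$. Differentiate it $l$ times, integrate along characteristics, and use the interpolation inequalities for products \cite{Ham2}. This gives
\[
\|a(t)\|_l\le C_l\|a\|_l+C_l\int_0^t\Big(\|s\|_2\|a(t')\|_l+\|s\|_{l+1}\big(1+\|a(t')\|_1\big)\Big)dt' .
\]
Gronwall's lemma, first for $l=1$, gives the first estimate for all $a(t)$. The second follows from $a^s-a+\delta s=\int_0^1[s,a(t)]\,dt$. For (2), take $\vartheta\in C_c^\infty(0,1)$ with integral $1$. The path $\sum_j2^{j+1}\vartheta\big(2^{j+1}(t-1+2^{-j})\big)s_j$ is smooth on $[0,1]$ and generates the isotopy.
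\end{proof}

\begin{definition}
A \emph{compact quotient} of $A$ is a compact Lie groupoid $G\rightrightarrows M$ together with a surjective Lie algebroid morphism $\lambda:A\to\Lie(G)$ covering the identity.
\end{definition}

The kernel of $\lambda$ is a bundle of Lie algebras, not necessarily locally trivial. Fix a compact quotient. By an \emph{orbit} we mean an orbit $O$ of $G$; it is a finite union of leaves of $A$. Let $F^kL$ consist of the cochains whose derivatives of order less than $k$ vanish on $O$. These are subcomplexes, and $[F^k,F^l]\subset F^{k+l-1}$. The \emph{formal deformation complex along $O$} is the complex of Taylor series
\[
\widehat L_O=\varprojlim L/F^kL .
\]

\subsubsection{Tubes}
Let $P$ be the source fiber and $K$ the isotropy group of $G$ at a point of $O$. Both are compact, and $O=P/K$. By the linearization theorem of Weinstein and Zung, in the form proved in \cite{CS}, $O$ has a saturated neighborhood $U$ with
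\[
U\cong(P\times B)/K,\qquad\Lie(G)|_U\cong(TP\times B)/K .
\]
Here $B$ is a ball around $0$ in an orthogonal representation $\R^n$ of $K$. We denote points of $B$ by $x$, and put $U_R=\{|x|<R\}\subset U$. Over $U$, split the DVB, write $A=\Lie(G)\oplus\ker\lambda$, and identify $\ker\lambda$, $E$ and $C$ with the pull-backs of their restrictions to $O$. We call these choices a \emph{tube} around $O$. We will shrink $B$ whenever convenient.

Let $\PP$ be the pull-back of $W[1]_E|_O$ to $P$. The pull-back of $W[1]_E|_U$ to $P\times B$ is then $\PP\times B$, and $\lambda^*$ embeds $\Omega^\bullet(P)$ in $C^\infty(\PP)$. The field $d_W$ has a unique $K$-invariant lift $Q$ to $\PP\times B$ with $Qf=\lambda^*d_Pf$ for $f\in C^\infty(P\times B)$. It is homological because $\lambda$ is a morphism, and it kills $C^\infty(B)$. So $Q$ is a $K$-equivariant family $(Q_x)_{x\in B}$ of linear homological vector fields on $\PP$, all restricting to $d_P$ on $\Omega^\bullet(P)$. Conversely, every such family descends to a VB-algebroid structure over $U$ for which $\lambda$ is a morphism.

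The differences $Q_x-Q_0$ are sections of a vector bundle of finite rank over $P$. The tube is \emph{analytic} if $x\mapsto Q_x-Q_0$ extends holomorphically to a neighborhood of $0\in\CC^n$, with values in smooth complex sections.

\begin{remark}\label{rem:analytic}
If $W=A=\Lie(G)$, then $Q_x=d_P$ and all tubes are analytic. Analytic tubes also exist when all data are real analytic and $G$ is the action groupoid of a compact group, or the holonomy groupoid of a foliation. In those cases the slice theorem and Reeb stability hold analytically, and the splittings above can be chosen analytic.
\end{remark}

\begin{theorem}[Rigidity of linear Lie brackets]\label{thm:main}
Let $(W\Rightarrow E;A\Rightarrow M)$ be a smooth VB-algebroid such that $M$ is compact and $A$ has a compact quotient. Each of the following conditions implies that $W$ is rigid.
\begin{enumerate}
\item $H^1_{\mathrm{def,lin}}(W)=0$, and $H^2_{\mathrm{def,lin}}(W)$ is Hausdorff, i.e.~$\delta L^1$ is closed in the $C^\infty$ topology.
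\item $H^1_{\mathrm{def,lin}}(W)=0$, and every orbit has an analytic tube.
\item $H^1(\widehat L_O)=0$ for every orbit $O$.
\end{enumerate}
\end{theorem}

The proof takes the rest of this section.

\subsection{The linear deformation complex in a tube}\label{sub:reduction}

Fix a tube. Take the linear vector fields on $\PP\times B$ modulo the submodule spanned by the fundamental fields of $K$. The operator $[Q,-]$ descends to this quotient, and the $K$-invariant part of the quotient is the complex $L|_U$. A principal connection on $P$ identifies the quotient with $C^\infty(B,\mathcal S)$, where $\mathcal S$ is the space of sections of
\[
\wedge^\bullet A^*\otimes\big(A[1]\oplus TO\oplus\R^n\oplus\End(C[1]\oplus E)\big)\longrightarrow P .
\]
Since $Q$ kills $C^\infty(B)$, the differential is an equivariant family of first order operators $D_x$ on $\mathcal S$, with $D_x^2=0$. Their coefficients are built from $Q_x$ and its first derivatives, and from the fundamental fields, which are affine in $x$. In an analytic tube they are therefore holomorphic in $x$. The symbol of $D_x$ at $\xi\in T^*P$ is exterior multiplication by $\lambda^*\xi$. As $\lambda^*$ is injective, \emph{every $(\mathcal S,D_x)$ is an elliptic complex}. Put $\HH=H(\mathcal S,D_0)$, a finite dimensional graded $K$-module. We complexify without further notice.

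\begin{proposition}\label{prop:reduction}
For small $B$ there are smooth equivariant families of differentials $d_x$ on $\HH$, of cochain maps $\iota_x:\HH\to\mathcal S$ and $\pi_x:\mathcal S\to\HH$, and of operators $\eta_x$ of degree $-1$ on $\mathcal S$, such that
\begin{equation}\label{eq:contraction}
\pi\iota=1,\qquad 1-\iota\pi=D\eta+\eta D .
\end{equation}
Over $B$, the operators $\iota,\pi,\eta$ are bounded from $C^{k+m}$ to $C^k$, with $m$ independent of $k$. In an analytic tube, $d_x$ is holomorphic in $x$.
\end{proposition}

\begin{proof}
Hodge theory for invariant metrics gives $\iota_0,\pi_0,\eta_0$, where $\eta_0$ is pseudodifferential of order $-1$. Put $T_x=D_x-D_0$. For small $x$, the order zero operators $1+\eta_0T_x$ and $1+T_x\eta_0$ are invertible on $L^2$. For the same $x$ they are invertible on every Sobolev space of positive order. Indeed, they are injective there, and they have index zero, since conjugation by a power of an invertible Laplacian changes them by a compact operator. The homological perturbation lemma \cite{Cr} now gives \eqref{eq:contraction} for
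\begin{gather*}
\iota_x=(1+\eta_0T_x)^{-1}\iota_0,\qquad \pi_x=\pi_0(1+T_x\eta_0)^{-1},\\
\eta_x=(1+\eta_0T_x)^{-1}\eta_0,\qquad d_x=\pi_0T_x\iota_x .
\end{gather*}
These are smooth families of bounded operators on each Sobolev space, and they are holomorphic if $T_x$ is. The Sobolev embedding on $P$ gives the $C^k$ bounds.
\end{proof}

These operators are $C^\infty(B)$-linear, so they preserve the order of vanishing at $x=0$. In particular
\begin{equation}\label{eq:formal}
H(\widehat L_O)\cong H\big(\HH[[x]]^K,d\big).
\end{equation}

\begin{lemma}\label{lem:1to3}
In Theorem \ref{thm:main}, condition (1) implies condition (3).
\end{lemma}

\begin{proof}
Let $u\in\HH^1[[x]]^K$ be closed. By Borel's lemma some $v\in L^1$ has Taylor series $\iota u$, and then $\delta v$ is flat along $O$. Let $\chi_i=\chi(i|x|)$, where $\chi$ is a bump function equal to $1$ near $0$. Since $d_A\chi_i=0$, we have $\delta(\chi_iv)=\chi_i\delta v$, which tends to $0$ in $C^\infty$. By the open mapping theorem there are $w_i\to0$ in $L^1$ with $\delta w_i=\delta(\chi_iv)$. The cocycles $\chi_iv-w_i$ are exact. Applying $\pi$, we see that every finite jet of $u$ is a limit of jets of coboundaries. These jets form a finite dimensional space, so $u\in d\HH^0[[x]]+(x)^k\HH^1[[x]]$ for all $k$. By Krull's intersection theorem $u\in d\HH^0[[x]]$. Averaging over $K$ gives an invariant primitive.
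\end{proof}

\subsection{From approximate primitives to rigidity}\label{sub:criterion}

\begin{definition}\label{def:ap}
We say that $W$ \emph{has approximate primitives} over a relatively compact open set $V\subset M$ if there are an integer $N\ge1$ and constants $C_k$ with the following property. For every $v\in L^1$ supported in $V$ and every $r\in(0,1]$ there is $s\in L^0$, supported in a fixed compact set, such that
\begin{align}
\|s\|_k&\le C_k\,r^{-N-k}\|v\|_N &&\text{for all }k\ge0,\label{eq:ap1}\\
\|v-\delta s\|_0&\le C_l\,r^{-N}\big(\|\delta v\|_N+r^l\|v\|_l\big)&&\text{for all }l\ge N.\label{eq:ap2}
\end{align}
\end{definition}

The next result is a variant of Moser's iteration \cite{Mos}. Its first part holds for every VB-algebroid.

\begin{theorem}\label{thm:criterion}\leavevmode
\begin{enumerate}
\item If $M$ is compact and $W$ has approximate primitives over $M$, then $W$ is rigid.
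\item Let $U$ be a tube around $O$, and assume that $W$ has approximate primitives over a neighborhood of $O$. Let $d_W+c$ be a VB-algebroid structure near $O$, with $c$ flat along $O$. Then, for all small $R$, its restriction to some neighborhood of $O$ is isomorphic to $W|_{U_{R/2}}$, by an isomorphism sending $O$ into $U_{R/4}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We treat both parts together. Let $r_0$ be small and $r_{j+1}=r_j^{3/2}$. In case (1) put $a_0=c$ and $\chi_j=1$.

In case (2) put $r_0=R^3$, $R_0=R$ and $R_{j+1}=R_j-2\sqrt{r_j}$. For small $R$ we have $\sum_j\sqrt{r_j}<R/8$. Let $a_0$ be $c$ times a rescaled bump function which is $1$ on $U_R$ and is supported in $U_{2R}$. Let $\chi_j$ be a function of $|x|$ which is supported in $U_{R_j}$, equals $1$ on $U_{R_j-\sqrt{r_j}}$, and satisfies $\|\chi_j\|_k\le C_kr_j^{-k/2}$. Note that $d_A\chi_j=0$.

Define inductively
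\[
v_j=\chi_ja_j,\qquad a_{j+1}=v_j^{\,s_j},
\]
where $s_j$ is an approximate primitive of $v_j$ at scale $r_j$. For $l\ge N+1$, put
\[
\varepsilon_j=\|a_j\|_{N+1},\qquad\mu_j=r_j^{\,l}\|a_j\|_l,\qquad\Lambda=6N+5,\qquad\kappa=2\Lambda+2 .
\]

\emph{One step.} Suppose that $\varepsilon_j\le r_j^\kappa$, and that $a_j$ solves the Maurer-Cartan equation on $M$, respectively on $U_{R_j}$. Write $r=r_j$. Since $\delta v_j=-\frac12\chi_j[a_j,a_j]$, we have
\[
\|v_j\|_N\le Cr^{-N}\varepsilon_j,\qquad\|\delta v_j\|_N\le Cr^{-N}\varepsilon_j^2,\qquad r^l\|v_j\|_l\le C_l(\mu_j+r^{l/2}).
\]
By \eqref{eq:ap1},
\begin{equation}\label{eq:s}
\|s_j\|_k\le C_kr^{-2N-k}\varepsilon_j\le C_kr^{3-k}.
\end{equation}
So Lemma \ref{lem:flow}(1) applies if $r_0$ is small. Together with \eqref{eq:ap2} it gives
\[
\|a_{j+1}\|_l\le C_lr^{-l}(\mu_j+1),\qquad\|a_{j+1}\|_0\le C_lr^{-4N-3}(\varepsilon_j^2+\mu_j+r^{l/2}).
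\]
By interpolation, $\varepsilon_{j+1}\le C_lr_{j+1}^{-N-1}(\|a_{j+1}\|_0+\mu_{j+1})$. Hence, for every $l\ge N+1$,
\begin{equation}\label{eq:rec}
\mu_{j+1}\le C_lr_j^{l/2}(\mu_j+1),\qquad\varepsilon_{j+1}\le C_lr_j^{-\Lambda}(\varepsilon_j^2+\mu_j+r_j^{l/2}).
\end{equation}
In case (1), $a_{j+1}$ is again a Maurer-Cartan element. In case (2), the flow of $s_j$ changes $|x|$ by less than $\sqrt{r_j}$, by \eqref{eq:s}. So $a_{j+1}$ solves the Maurer-Cartan equation on $U_{R_{j+1}}$, and there it agrees with the transform of $a_0$ by $s_0,\dots,s_j$.

\emph{Induction.} Take $l=6\kappa+2$ and assume $\|a_0\|_l\le r_0^\kappa$. In case (1) this defines the neighborhood of $d_W$. In case (2) it holds for small $R$, because $c$ is flat. We claim that $\varepsilon_j\le r_j^\kappa$ and $\mu_j\le r_j^{2\kappa}$ for all $j$. This is true for $j=0$. If it is true for $j$, and $r_0$ is small, then \eqref{eq:rec} gives
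\[
\mu_{j+1}\le2C_lr_j^{3\kappa+1}\le r_{j+1}^{2\kappa},\qquad\varepsilon_{j+1}\le3C_lr_j^{3\kappa/2+1}\le r_{j+1}^\kappa .
\]

\emph{Smoothness.} The sequence is now constructed, and \eqref{eq:rec} holds for every $l\geq N+1$. As $C_lr_j^{l/2}\to0$, the $\mu_j$ are bounded, and then $\mu_j=O(r_j^{l/3})$. Suppose that $\varepsilon_j=O(r_j^\nu)$ for some $\nu\ge\kappa$. Taking $l\ge6\nu$, we get
\[
\varepsilon_{j+1}=O(r_j^{2\nu-\Lambda})=O(r_{j+1}^{\nu+2/3}).
\]
So $\varepsilon_j=O(r_j^\nu)$ for every $\nu$, and by \eqref{eq:s} $\|s_j\|_k=O(r_j)$ for every $k$. Lemma \ref{lem:flow}(2) provides a smooth isotopy. Since $a_j\to0$, it carries $d_W+a_0$ to a vector field equal to $d_W$ on $M$, respectively on $U_{R/2}$. In case (2) it changes $|x|$ by less than $R/8$. So the preimage of $U_{R/2}$ lies in $U_R$, where $a_0=c$, and the image of $O$ lies in $U_{R/4}$.
\end{proof}

\subsection{Approximate primitives in an analytic tube}\label{sub:analytic}

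We begin with the finite dimensional model. Let
\[
\HH^0\xrightarrow{\ \alpha(x)\ }\HH^1\xrightarrow{\ J(x)\ }\HH^2
\]
be $K$-equivariant matrices, holomorphic near $0\in\CC^n$. Equivariant maps from $\R^n$ or $\CC^n$ to a $K$-module will be called \emph{invariant}. Consider the condition
\begin{equation}\label{eq:E}
\parbox{0.82\textwidth}{every invariant holomorphic germ $u$ at $0$ with $Ju=0$ equals $\alpha\sigma$ for some invariant holomorphic germ $\sigma$.}
\end{equation}

\begin{proposition}\label{prop:model}
Assume \eqref{eq:E}. For every small enough ball $B_0\subset\R^n$ around $0$ there are $N$ and constants $C_k$ as follows. For every invariant $u\in C_c^\infty(B_0,\HH^1)$ and every $r\in(0,1]$ there is an invariant $\sigma\in C_c^\infty(3B_0,\HH^0)$ such that, for all $k\ge0$ and $l\ge1$,
\[
\|\sigma\|_k\le C_kr^{-N-k}\|u\|_0,\qquad\|u-\alpha\sigma\|_0\le C_lr^{-N}\big(\|Ju\|_0+r^l\|u\|_l\big).
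\]
\end{proposition}

\begin{proof}
We may assume that $r$ is small. We write $\mathbb B(x,r)$ for balls in $\CC^n$, and we enlarge $N$ finitely many times.

\emph{Step 1: generators.} Let $Z$ be the module of holomorphic germs at $0$ killed by $J$, and let $F=Z/(x)Z$. By the Artin-Rees lemma, the projection $Z\to F$ factors through a finite jet. So we can average a linear section of it over $K$ and get an equivariant section. This is an equivariant holomorphic matrix $\beta(x):F\to\HH^1$. By Nakayama's lemma and Oka's coherence theorem, its columns generate the sheaf $\ker J$ near $0$.

By the Hilbert-Weyl theorem, the invariant polynomial maps $\CC^n\to F$ are generated over the invariant polynomials by finitely many of them, say $e_1,\dots,e_p$. By \eqref{eq:E},
\begin{equation}\label{eq:gen}
\beta e_i=\alpha\sigma_i
\end{equation}
for invariant holomorphic germs $\sigma_i$. Take $B_0$ so small that all this holds near the closure of $4B_0$, and that Lemma \ref{lem:division} applies there to $J$, $\beta$ and $e=(e_1,\dots,e_p)$.

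\emph{Step 2: holomorphic smoothing.} Let $\varphi$ be a radial function whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. Let $S_r$ be convolution with $r^{-n}\varphi(\cdot/r)$. It preserves invariance and fixes polynomials, and $S_ru$ is entire. Let $T_xu$ be the Taylor polynomial of $u$ of degree $l-1$ at a real point $x$. The function $\varphi$ decays rapidly on $\{|\operatorname{Im}z|\le1\}$. So Taylor's formula gives, on $\mathbb B(x,r)$,
\begin{equation}\label{eq:smoothing}
|S_ru|\le C\|u\|_0,\qquad|S_ru-T_xu|\le C_lr^l\|u\|_l .
\end{equation}
For $x\in2B_0$ we also have $|J\,T_xu-T_x(Ju)|\le C_lr^l\|u\|_l$ on this ball. Applying \eqref{eq:smoothing} to both $u$ and $Ju$, we find
\begin{equation}\label{eq:JS}
\sup_{\mathbb B(x,r)}|JS_ru|\le C_l\big(\|Ju\|_0+r^l\|u\|_l\big).
\end{equation}

\emph{Step 3: approximation by an element of the kernel.} Lemma \ref{lem:division} gives a holomorphic $u_x$ on $\mathbb B(x,\theta r)$ with
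\[
Ju_x=JS_ru,\qquad|u_x|\le Cr^{-N}\sup_{\mathbb B(x,r)}|JS_ru| .
\]
By Cartan's Theorem B, $S_ru-u_x$ is in the image of $\beta$ on this ball. We use Lemma \ref{lem:division} again, decreasing $\theta$. It gives $w_x$ on $\mathbb B(x,\theta r)$ with
\[
S_ru-u_x=\beta w_x,\qquad|w_x|\le Cr^{-N}\|u\|_0 .
\]
Let $x$ run over the points near $B_0$ of a grid with mesh proportional to $r$. Take functions $\psi_x$, supported in the real balls of radius $\theta r/2$ around these points, with $\sum\psi_x=1$ on $B_0$ and $\|\psi_x\|_k\le C_kr^{-k}$. Then
\[
u-\beta\sum\psi_xw_x=\sum\psi_x(u-S_ru+u_x).
\]
Let $w$ be the average of $\sum\psi_xw_x$ over $K$. It is supported in $2B_0$. The Cauchy estimates, \eqref{eq:smoothing} and \eqref{eq:JS} give
\begin{equation}\label{eq:w}
\|w\|_k\le C_kr^{-N-k}\|u\|_0,\qquad\|u-\beta w\|_0\le C_lr^{-N}\big(\|Ju\|_0+r^l\|u\|_l\big).
\end{equation}

\emph{Step 4: expansion in the generators.} We claim that $w=\sum f_ie_i$, for invariant functions $f_i\in C_c^\infty(3B_0)$ with
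\begin{equation}\label{eq:f}
\|f_i\|_k\le C_k\|w\|_{k+N+1}.
\end{equation}
(Without the estimate this is classical \cite{Poe}.) Put $t_j=2^{-j}t_0$, with $t_0$ small and fixed. Write $w=\sum_jw^{(j)}$, where $w^{(0)}=S_{t_0}w$ and $w^{(j)}=(S_{t_j}-S_{t_{j-1}})w$. By \eqref{eq:smoothing}, $|w^{(j)}|\le C_lt_j^l\|w\|_l$ on every $\mathbb B(x,t_j)$ with real center.

Each $w^{(j)}$ is entire and invariant. So it is a locally uniform limit of invariant polynomial maps, and these lie in the image of $e$. Lemma \ref{lem:division} and Montel's theorem give solutions of $ef=w^{(j)}$ on the balls $\mathbb B(x,\theta t_j)$, bounded by $Ct_j^{-N}\sup_{\mathbb B(x,t_j)}|w^{(j)}|$. Patch them as in Step 3. We get $f^{(j)}$ with $ef^{(j)}=w^{(j)}$ on $3B_0$ and
\[
\|f^{(j)}\|_k\le C_{k,l}\,t_j^{l-N-k}\|w\|_l .
\]
Take $l=k+N+1$ and sum over $j$. Then multiply by a fixed cut-off function and average over $K$. This proves the claim.

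Finally put $\sigma=\sum f_i\sigma_i$. By \eqref{eq:gen}, $\alpha\sigma=\beta w$. The estimates follow from \eqref{eq:w} and \eqref{eq:f}.
\end{proof}

\begin{remark}
Condition \eqref{eq:E} does not give homotopy operators with a fixed loss of derivatives. Take $K$ trivial, $\alpha=0$ and $J=x_1^2+x_2^{2m}$, and let $u_t$ be a bump function of height $1$ and radius $t/2$ centered at $(0,t)$. Then $\|u_t\|_l\le C_lt^{-l}$, while $\|u_t/J\|_k$ grows at least like $t^{-mk}$ for even $k$. So a left inverse of $J$ needs $mk$ derivatives to control $k$ of them.
\end{remark}

\begin{theorem}\label{thm:analytic}
Let $U$ be an analytic tube around $O$. If $H^1(L)=0$ or $H^1(\widehat L_O)=0$, then $W$ has approximate primitives over a neighborhood of $O$.
\end{theorem}

\begin{proof}
Let $\alpha$ and $J$ be the components of the differential $d$ of Proposition \ref{prop:reduction}. We check \eqref{eq:E}. Let $u$ be an invariant holomorphic germ with $Ju=0$. If $H^1(\widehat L_O)=0$, then $u$ has a formal primitive by \eqref{eq:formal}. If $H^1(L)=0$, take a radial bump function $\chi$ equal to $1$ near $0$. The cocycle $\iota(\chi u)$, extended by zero, is $\delta s$ for some $s$, and the Taylor series of $\pi s$ is a formal primitive of $u$. Formal power series are faithfully flat over convergent ones. So in both cases there is a convergent primitive, which we average over $K$.

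Now let $v\in L^1$ be supported over $B_0$, and let $\sigma$ be given by Proposition \ref{prop:model} for $u=\pi v$. Let $S'_r$ be the usual smoothing operators on sections \cite{Ham2}, with values supported in a fixed compact subset of $U$. They satisfy $\|S'_rf\|_k\le C_kr^{-k}\|f\|_0$ and $\|f-S_r'f\|_1\le C_lr^{l-1}\|f\|_l$. Put $s=\iota\sigma+S_r'\eta v$. By \eqref{eq:contraction},
\[
v-\delta s=\iota(u-\alpha\sigma)+\eta\delta v+\delta(1-S_r')\eta v,\qquad Ju=\pi\delta v .
\]
The operators $\iota,\pi,\eta$ lose at most $m$ derivatives. So \eqref{eq:ap1} and \eqref{eq:ap2} hold for the real part of $s$, with a larger $N$.
\end{proof}

\subsection{From formal vanishing to analyticity}\label{sub:smooth}

In the next three statements $W$ is only smooth, and $O$ is an orbit with $H^1(\widehat L_O)=0$.

\begin{lemma}\label{lem:determinacy}
There is $k$ with the following property. Every VB-algebroid structure $d_W+c$ near $O$ with $c\in F^kL^1$ is carried, by a DVB automorphism fixing the points of $O$, to one that differs from $d_W$ by a cochain flat along $O$.
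\end{lemma}

\begin{proof}
By the Artin-Rees lemma and averaging, there is $k_0$ such that a coboundary of order at least $q$ in $\HH[[x]]^K$ has a primitive of order at least $q-k_0$. Put $k=k_0+2$.

Let $a\in F^qL^1$, $q\ge k$, solve the Maurer-Cartan equation near $O$. Then $\delta a\in F^{2q-1}$. We work with Taylor series. There is an invariant $u$ of order at least $2q-1-k_0$ with $du=d\pi a$. The cocycle $\pi a-u$ has order at least $q$. So it equals $d\sigma$, for an invariant $\sigma$ of order at least $q-k_0$. Let $s\in F^{q-k_0}L^0$ have Taylor series $\iota\sigma+\eta a$. Then $a-\delta s$ has Taylor series $\iota u+\eta\delta a$, so it lies in $F^{2q-1-k_0}\subset F^{q+1}$. The solution $a(t)$ of \eqref{eq:gauge} stays in $F^q$, and $[s,a(t)]\in F^{q+1}$. Therefore $a^s\in F^{q+1}$.

Starting from $c$ and iterating, we get $s_j\in F^{j+2}L^0$, $j\ge0$. Only their Taylor series matter. So we may cut them off close enough to $O$ that $\|s_j\|_j\le2^{-j^2}$. Now apply Lemma \ref{lem:flow}(2).
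\end{proof}

We will use the equivariant form of Artin's approximation theorem, due to Bierstone and Milman \cite{BM}. It says the following. Let a compact group act linearly on the variables $x$ and $y$. Let $\hat y(x)$, with $\hat y(0)=0$, be an equivariant formal solution of a system of real analytic equations $f(x,y)=0$. Then there are equivariant convergent solutions agreeing with $\hat y$ to any prescribed order.

\begin{lemma}\label{lem:artin}
For every $k$ there is a VB-algebroid structure $W'$ near $O$, with an analytic tube, that agrees with $W$ modulo $F^k$ up to a DVB automorphism covering the identity.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ consist of the linear vector fields on $\PP$ that kill $\Omega^\bullet(P)$. These are the sections over $P$ of
\[
\wedge^\bullet A^*\otimes\big((\ker\lambda)[1]\oplus\End(C[1]\oplus E)\big).
\]
With $\partial=[Q_0,-]$ they form an elliptic DGLA, whose bracket is pointwise. The differences $\omega(x)=Q_x-Q_0$ are an equivariant family of Maurer-Cartan elements of $\mathfrak g$. Conversely, every such family defines a VB-algebroid structure on the tube.

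We apply Kuranishi's construction (see \cite{GM}). Let $\Pi$ be the harmonic projection and $h$ the Hodge homotopy of $\mathfrak g$, for invariant metrics. For small complex harmonic $y$ of degree one, the equation
\[
\Phi=y-\tfrac12h[\Phi,\Phi]
\]
has a unique small solution $\Phi(y)$ in a Sobolev space of high order. The map $\Phi$ is equivariant and holomorphic. As $h$ gains a derivative and the bracket loses none, it is holomorphic with values in smooth sections. If $\Pi[\Phi,\Phi]=0$, then the curvature $\Omega=\partial\Phi+\frac12[\Phi,\Phi]$ satisfies $\Omega=h[\Omega,\Phi]$, so it vanishes for small $y$.

Consider the Taylor series $\sum_{j\ge1}\omega_j$ of $\omega$. The gauge transformation by $h\omega_j$ does not change the terms of lower order. It replaces $\omega_j$ by $\omega_j-\partial h\omega_j$, which is killed by $h$. Doing this for $j=1,2,\dots$ gives an equivariant formal Maurer-Cartan element $\hat\omega$ with $h\hat\omega=0$. Put $\hat y=\Pi\hat\omega$. Then $\hat\omega=\hat y-\frac12h[\hat\omega,\hat\omega]$, so $\hat\omega=\Phi(\hat y)$. Hence $\hat y$ is a formal solution of the finite analytic system $\Pi[\Phi(y),\Phi(y)]=0$.

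Let $y(x)$ be an equivariant convergent solution agreeing with $\hat y$ to order $k$. The family $Q_0+\Phi(y(x))$ defines $W'$. The first $k$ gauge transformations above are generated by polynomials in $x$, and their composition is the required smooth automorphism.
\end{proof}

\begin{theorem}\label{thm:smooth}
If $H^1(\widehat L_O)=0$, then the restriction of $W$ to a neighborhood of $O$ is isomorphic to a VB-algebroid on an analytic tube. Moreover, $W$ has approximate primitives over a neighborhood of $O$.
\end{theorem}

\begin{proof}
Take $k$ from Lemma \ref{lem:determinacy}, and then $W'$ from Lemma \ref{lem:artin}. Near $O$, the structure $W$ is isomorphic to $d_{W'}+c$, with $c$ flat along $O$. In particular the formal deformation complexes of $W$ and $W'$ are isomorphic. By Theorem \ref{thm:analytic}, $W'$ has approximate primitives near $O$. Apply Theorem \ref{thm:criterion}(2) to $W'$. For small $R$, it identifies $W$ near $O$ with $W'|_{U_{R/2}}$, in such a way that $O$ is sent into $U_{R/4}$.

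Let $\chi$ be a function of $|x|$ which is supported in $U_{R/2}$ and equals $1$ on $U_{R/4}$. Let $v$ be a cochain of $W'$ supported in $U_{R/4}$, with approximate primitive $s$. Then $\chi s$ is also an approximate primitive, because $v-\delta(\chi s)=\chi(v-\delta s)$. It can be transported to $W$, and this changes the norms by bounded factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:1to3} and Theorems \ref{thm:analytic} and \ref{thm:smooth}, in all three cases $W$ has approximate primitives over a neighborhood of each orbit. Bump functions of $|x|$ in small tubes give a finite partition of unity $\chi_i$, subordinate to these neighborhoods, with $d_A\chi_i=0$. For $v\in L^1$ we have $\delta(\chi_iv)=\chi_i\delta v$. So a sum of approximate primitives of the $\chi_iv$ is an approximate primitive of $v$. Theorem \ref{thm:criterion}(1) concludes the proof.
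\end{proof}

Lemma \ref{lem:determinacy} and Theorems \ref{thm:smooth} and \ref{thm:criterion}(2) also give a statement about a single orbit.

\begin{corollary}
If $H^1(\widehat L_O)=0$, there is $k$ such that every smooth VB-algebroid structure with the same $k$-jet as $W$ along $O$ is isomorphic, near $O$, to the restriction of $W$ to a tube.
\end{corollary}

\section{Examples and applications}\label{sec:examples}

In this section $M$ is compact. The first three subsections concern structures related to those in \cite{CM} and \cite{LV}. In the last two the Lie algebroid does not come from a compact groupoid.

\subsection{Lie algebroids of compact groupoids}

Let $W=A=\Lie(G)$, with $G$ compact. By Remark \ref{rem:analytic} all tubes are analytic. If the source fibers of $G$ are $2$-connected, then $H^1_{\mathrm{def}}(A)=0$ by \cite{AS}. So Theorem \ref{thm:main}(2) contains the non-linear counterpart of the conjecture in \cite{CM}.

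\begin{proposition}
The Lie algebroid $A$ of a compact groupoid is rigid if $H^1_{\mathrm{def}}(A)=0$. In particular, it is rigid if the source fibers are $2$-connected.
\end{proposition}

\subsection{Partial connections}

Let $\mathcal F$ be a foliation whose leaves are compact with finite holonomy. Its holonomy groupoid is compact. A flat $\mathcal F$-connection $\nabla$ on $E\to M$ defines a VB-algebroid over $T\mathcal F$. Let $\tilde\nu$ be the bundle whose sections are the derivations of $E$ modulo the image of $\nabla$. By \cite[Subsection 2.4]{LV} there is a continuous quasi-isomorphism $L\to\Omega^\bullet(\mathcal F,\tilde\nu)$. A cocycle of $L$ is exact precisely when its image is, so $H^2(L)$ is Hausdorff if $H^2(\mathcal F,\tilde\nu)$ is. Theorem \ref{thm:main} gives the following.

\begin{proposition}
Assume that $H^1(\mathcal F,\tilde\nu)=0$. Assume also that $H^2(\mathcal F,\tilde\nu)$ is Hausdorff, or that $(\mathcal F,\nabla)$ is real analytic. Then every smooth foliation with a flat partial connection close enough to $(\mathcal F,\nabla)$ is isomorphic to it.
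\end{proposition}

For $E=0$ the tubes are analytic and the second assumption is not needed. This case contains Hamilton's theorem \cite{Ham1}.

\subsection{Lie algebra actions on two-term complexes}

Let $H$ be a compact connected semisimple Lie group acting on $M$, and let $\partial:C\to E$ be a smooth morphism of equivariant vector bundles. The infinitesimal action on the complex $C\to E$ defines a VB-algebroid $W_\partial$ over $\mathfrak h\ltimes M$, with core-anchor $\partial$.

\begin{proposition}
Assume that every equivariant map $C\to E$ has the form $\Delta_E\circ\partial-\partial\circ\Delta_C$, where $\Delta_C$ and $\Delta_E$ are invariant derivations with the same symbol. Then $W_\partial$ is rigid. In particular, $\mathfrak h\ltimes E$ is rigid for every equivariant vector bundle $E$.
\end{proposition}

\begin{proof}
The complex $L$ is the Chevalley-Eilenberg complex of $\mathfrak h$ with values in a complex $\mathcal T^{-1}\to\mathcal T^0\to\mathcal T^1$. Here $\mathcal T^{-1}=C^\infty(M,\mathfrak h)\oplus\Gamma(\Hom(E,C))$, the space $\mathcal T^0$ consists of pairs of derivations with the same symbol, and $\mathcal T^1=\Gamma(\Hom(C,E))$. The same holds for $\widehat L_O$, with the spaces $\widehat{\mathcal T}^j$ of Taylor series. These are smooth Fr\'echet $H$-modules, so averaging gives $H^i(\mathfrak h,\widehat{\mathcal T}^j)=H^i(\mathfrak h)\otimes(\widehat{\mathcal T}^j)^H$. This is zero for $i=1,2$. Hence $H^1(\widehat L_O)$ is a subquotient of the cokernel of $(\widehat{\mathcal T}^0)^H\to(\widehat{\mathcal T}^1)^H$. By Borel's lemma and the assumption, the cokernel is zero. Apply Theorem \ref{thm:main}(3). For the last statement take $C=0$.
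\end{proof}

\subsection{Bundles of Lie algebras}

A Lie algebroid with zero anchor has the unit groupoid as a compact quotient, and the orbits are points. Let $q$ be a smooth map from $M$ to the symmetric $3\times3$ matrices. Let $A_q$ be $M\times\R^3$, with zero anchor and bracket $[u,v]=q(u\times v)$. Every unimodular Lie algebra of dimension three has this form, and the isomorphism type of the fiber jumps with the rank of $q$.

\begin{proposition}
If $q$ is transverse to the manifolds of symmetric matrices of fixed rank, which is the generic case, then $A_q$ is a rigid Lie algebroid.
\end{proposition}

\begin{proof}
We work with Taylor series at a point. By transversality, $\det q$ is a unit times the determinant of a symmetric matrix (possibly empty) of independent coordinates. So its Taylor series is not zero.

Let $c$ be a $1$-cocycle. The vanishing of the symbol of $\delta c$ says that $\sigma_c\circ q=0$, so $\sigma_c=0$. Thus $c(u,v)=p(u\times v)$ for a matrix $p$. The linearized Jacobi identity says that $q$ kills the axial vector of the skew part of $p$. So $p$ is symmetric.

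The coboundaries are the matrices $\xi(q)+Xq+qX^{t}-\operatorname{tr}(X)q$, for vector fields $\xi$ and matrices $X$. The map $X\mapsto X-\frac12\operatorname{tr}(X)$ is invertible, so the last three terms span the tangent space at $q$ to the manifold of matrices of the same rank. By transversality and Nakayama's lemma, every symmetric $p$ is a coboundary. Apply Theorem \ref{thm:main}(3).
\end{proof}

\subsection{Non-integrable Lie algebroids}

Let $X$ and $Y$ be compact connected manifolds with $H^1(X;\R)=0$ and $H^2(X;\R)\ne0$. A smooth family $(\omega_y)_{y\in Y}$ of closed $2$-forms on $X$ defines a central extension $A_\omega=TX\oplus\R$ of the Lie algebroid $TX\times Y\Rightarrow X\times Y$. The groupoid $X\times X\times Y$ is a compact quotient of it. Put $f(y)=[\omega_y]\in H^2(X;\R)$.

\begin{proposition}
If $\R f(y)+\operatorname{im}d_yf=H^2(X;\R)$ for all $y\in Y$, then $A_\omega$ is rigid.
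\end{proposition}

\begin{proof}
We have $A_\omega[1]=T[1]X\times Y\times\R[1]$. The homological vector field is $d_X+\omega\,\partial_\tau$, where $\tau$ is the coordinate on $\R[1]$. We work with Taylor series along $X\times\{y\}$.

The vector fields that kill $\Omega^\bullet(X)$ form a subcomplex. The quotient is contractible, since it is induced from the complex of vector fields on $T[1]X$, which has an $\Omega^\bullet(X)$-linear contraction. Filter the subcomplex by giving weight $1$ to $\tau$ and $-1$ to $\partial_\tau$. The first page of the spectral sequence is the $d_X$-cohomology. As $H^1(X)=0$, its part of degree one is spanned by $H^2(X)\partial_\tau$ and by the elements $\tau\xi$, where $\xi$ is a formal vector field on $Y$. Up to signs, the next differential acts by
\[
\tau\partial_\tau\mapsto f\,\partial_\tau,\qquad\xi\mapsto\xi(f)\,\partial_\tau,\qquad\tau\xi\mapsto f\,\xi\pm\xi(f)\,\tau\partial_\tau .
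\]
By the assumption, the first two formulas give all of $H^2(X)\partial_\tau$. The third map is injective, because the $1$-jet of $f$ at $y$ is not zero. So Theorem \ref{thm:main}(3) applies.
\end{proof}

Take $X=S^2$, $Y=S^1$ and $\omega_y=\sin y\cdot\omega_0$, where $\omega_0$ is an area form of total area $1$. The monodromy group over $y$ is $\sin y\cdot\mathbb Z$. These groups are not uniformly discrete near $y=0$, so $A_\omega$ is not integrable, by the theorem of Crainic and Fernandes \cite{CF}.

\begin{corollary}
There is a rigid non-integrable Lie algebroid of rank three over $S^2\times S^1$. In particular, on its underlying vector bundle the non-integrable brackets have non-empty interior in the space of all Lie algebroid structures.
\end{corollary}

\appendix

\section{Division by a holomorphic matrix on small balls}\label{app}

The proof below follows the induction used for polynomial matrices in the Ehrenpreis-Palamodov theory, as presented by H\"ormander \cite[Section 7.6]{Hor}. We need a version in which the radius tends to zero and shrinks only by a \emph{constant factor}. For this, the direction of Weierstrass division has to depend on the ball. A different uniform division theorem, for two fixed balls and a varying matrix, is in \cite{DFT}.

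\begin{applemma}\label{lem:division}
Let $\gamma$ be a matrix of functions holomorphic near $0\in\CC^n$. There are $\varepsilon,C,N>0$ and $\theta\in(0,1)$ with the following property. If $|x|<\varepsilon$, $0<r<\varepsilon$, and $s$ is a holomorphic vector on $\mathbb B(x,r)$, then there is a holomorphic $s'$ on $\mathbb B(x,\theta r)$ with
\[
\gamma s'=\gamma s,\qquad|s'|\le Cr^{-N}\sup_{\mathbb B(x,r)}|\gamma s| .
\]
\end{applemma}

\begin{proof}
We use induction on $n$. The case $n=0$ is linear algebra. We call a function \emph{controlled} if it satisfies a bound of the stated form.

\emph{Reduction to one row.} Let $\gamma_1$ be the first row of $\gamma$, and let $\gamma_2$ consist of the others. The case of one row gives a controlled $s_1$ with $\gamma_1s_1=\gamma_1s$. Fix a matrix $\beta$ whose columns generate the sheaf $\ker\gamma_1$ near $0$. By Cartan's Theorem B, $s-s_1=\beta t$ on the ball where $s_1$ is defined. Then $\gamma_2\beta t=\gamma_2(s-s_1)$ is controlled. By induction on the number of rows, there is a controlled $t'$ with $\gamma_2\beta t'=\gamma_2\beta t$. Take $s'=s_1+\beta t'$.

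So let $\gamma=(g_1,\dots,g_p)$. We may assume that $g=g_1$ vanishes at $0$ to a finite order $m\geq1$, since the other cases are trivial.

\emph{Choice of a direction.} Fix a finite set $\Theta$ of unit vectors with two properties: the leading form of $g$ is non-zero at each of them, and no non-zero homogeneous polynomial of degree at most $m$ vanishes on all of them. For each $e\in\Theta$ fix unitary coordinates $(z',z_n)$ whose last axis is $\CC e$. We claim that there is $\theta_0\in(0,1/4)$ such that, for all small $x$ and $r$, some $e\in\Theta$ and some $\rho\in[1/4,1/2]$ satisfy
\begin{equation}\label{eq:lower}
|g(z)|\ge\theta_0r^m\qquad\text{for }|z'-x'|\le\theta_0r,\quad|z_n-x_n|=\rho r .
\end{equation}

To see this, let $\nu$ be the largest modulus of a coefficient of degree at most $m$ of $z\mapsto g(x+rz)$. Then $\nu\ge C^{-1}r^m$. So, on the unit ball, $g(x+rz)/\nu$ is within $O(r)$ of a polynomial $q$ of degree at most $m$ whose largest coefficient has modulus $1$. Such a $q$ is not identically zero on the line $\CC e$, for some $e\in\Theta$. So it has no zero on some circle of radius $\rho\in[1/4,1/2]$ in that line. The same $e$ and $\rho$ give a lower bound for all nearby polynomials, on a neighborhood of the circle. As the polynomials $q$ form a compact set, the claim follows.

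\emph{Division.} For each of the finitely many $e$, Weierstrass preparation and division let us multiply $\gamma$ on the right by a fixed invertible matrix, so that $g$ becomes a monic polynomial of degree $m$ in $z_n$ and the other $g_i$ become polynomials in $z_n$. This changes $g$ by a unit, so \eqref{eq:lower} persists up to a constant. Let $\gamma'(z')$ be the matrix of the map
\[
(t_2,\dots,t_p)\longmapsto\sum_{i\ge2}g_it_i\bmod g
\]
on polynomials of degree less than $m$ in $z_n$. It is a fixed holomorphic matrix in $n-1$ variables.

Given $x$ and $r$, choose $e$ and $\rho$ as in \eqref{eq:lower}. For $u$ holomorphic on $\mathbb B(x,r)$ and $|z'-x'|<\theta_0r$, put
\[
\mathcal R(u)(z)=\frac1{2\pi i}\oint_{|\zeta-x_n|=\rho r}\frac{u(z',\zeta)}{g(z',\zeta)}\,\frac{g(z',\zeta)-g(z',z_n)}{\zeta-z_n}\,d\zeta .
\]
This is a polynomial of degree less than $m$ in $z_n$, with coefficients bounded by $Cr^{-m}\sup|u|$. By Cauchy's formula, $u-\mathcal R(u)$ is divisible by $g$ inside the circle. Moreover $\mathcal R(gu)=0$ and $\mathcal R(z_nu)\equiv z_n\mathcal R(u)\bmod g$. For $u=\gamma s$ we get
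\[
\mathcal R(u)\equiv\sum_{i\ge2}g_i\mathcal R(s_i)\bmod g .
\]
So $\mathcal R(u)$ is controlled and lies in the image of $\gamma'$. By the induction hypothesis there are controlled $t_2,\dots,t_p$, defined for $|z'-x'|<\theta r$, with $\sum g_it_i\equiv\mathcal R(u)\bmod g$. Then
\[
t_1=\Big(u-\sum_{i\ge2}g_it_i\Big)\Big/g
\]
is holomorphic on and inside the circle. It is controlled on the circle by \eqref{eq:lower}, and inside by the maximum principle. Take $s'=(t_1,\dots,t_p)$.
\end{proof}

\end{document}
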